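\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\sW}{\mathsf W}
\newcommand{\sD}{\mathsf D}
\newcommand{\sh}{\mathsf h}
\newcommand{\se}{\mathsf e}
\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}
\newcommand{\llbracket}{\mathopen{[\![}}
\newcommand{\rrbracket}{\mathclose{]\!]}}
\newcommand{\mres}{\mathbin{\llcorner}}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
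\DeclareMathOperator{\osc}{osc}
\allowdisplaybreaks[1]

\title{Regularity and Compactness for Branched\\ Stable Minimal Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}
Let $V$ be a stationary integral $n$-varifold in an open subset of $\R^{n+1}$ whose smoothly immersed part is two-sided and stable. Suppose that the non-immersed points at which no tangent cone is a hyperplane form an $\cH^{n-1}$-null set. We prove that the whole non-immersed set is then countably $(n-2)$-rectifiable. Nothing is assumed about the dimension, the multiplicity, or the size of the set of flat singular points. The triple junction shows that the size hypothesis is optimal.

The main step is a decay estimate for the density excess. Its proof never tests the stability inequality across the unknown part of the singular set.

It follows that two-sided stable minimal immersions with an $\cH^{n-1}$-null singular set form a compact class under local mass bounds, and that they are sums of $C^{1,\alpha}$ multiple-valued graphs outside a set of codimension three. We also deduce Luchese's conjecture that branch sets of stationary $C^{1,\alpha}$ multiple-valued graphs in codimension one have zero $2$-capacity.
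\end{abstract}

\tableofcontents

\section{Introduction}

The regularity and compactness theory of embedded stable minimal hypersurfaces was built in two stages. Schoen and Simon \cite{SS81} treated singular sets of locally finite $\cH^{n-2}$-measure. Such sets have zero $2$-capacity, so the stability inequality can be tested across them. Wickramasekera \cite{Wic14} removed this restriction and required only the absence of classical singularities. In particular, he showed that it is enough for the singular set to be $\cH^{n-1}$-null, which is optimal.

For immersed hypersurfaces, sheets may cross and may branch \cite{SW07}, and the theory is less complete. Multiplicity two was studied in \cite{Wic08,SW16,KW21}. The structure theory of Minter and Wickramasekera \cite{MW24} applies near a hyperplane of any multiplicity $Q$, but it excludes crossings of fewer than $Q$ sheets. Minter and Xiao \cite{MX26} obtained optimal results when the non-immersed set is $\cH^{n-2}$-null, which rules out branching.

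The results that allow arbitrary crossings and branching assume a singular set of zero $2$-capacity. In this class, Lipschitz sheeting was proved by Bellettini \cite{Bel25} near a hyperplane, and by Wang and Zhang \cite{WZ26} near cones with a spine of dimension at least $n-2$. Luchese \cite{Luc26b} and Stanbury \cite{Sta26} improved the sheets to $C^{1,\alpha}$. Using \cite{KMW26,Luc26a}, they deduced that varifold limits have singular sets of dimension at most $n-2$. Stanbury proved that the class is compact when $n=2$. For $n\ge3$, Luchese reduced compactness to his Conjecture~$(\star)$, which asserts that the branch set of a stationary $C^{1,\alpha}$ multiple-valued graph in codimension one has zero $2$-capacity.

In this paper we prove compactness in every dimension, and we replace the capacity assumption by the optimal size assumption. Let $V$ be a stationary integral $n$-varifold in an open subset of $\R^{n+1}$, and let $\sing V$ be the set of points near which it is not smoothly immersed. Suppose that the immersed part is two-sided and stable. Theorem~\ref{thm:regularity} states that if
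\begin{equation}\label{eq:H}
\cH^{n-1}\bigl(\{x\in\sing V:\text{no tangent cone at $x$ is a multiple of a hyperplane}\}\bigr)=0,
\end{equation}
then
\[
\sing V\quad\text{is countably $(n-2)$-rectifiable.}
\]
In particular, this holds whenever $\cH^{n-1}(\sing V)=0$. Thus zero capacity becomes a conclusion, and the sheeting theorems of \cite{Bel25,WZ26,Luc26b,Sta26} hold under \eqref{eq:H}. Theorem~\ref{thm:compactness} shows that these varifolds form a compact class under local mass bounds. Corollary~\ref{cor:branch} proves Conjecture~$(\star)$, with rectifiability in place of zero capacity. That corollary was known for two-valued graphs \cite{KW21}, and its linear analogue is proved in \cite{Sta26}.

Under \eqref{eq:H} the second fundamental form is not known to be square integrable, and the De Giorgi iteration of \cite{Bel25,WZ26} cannot be started. We consider the closed set $\Sigma$ of points near which the conclusion fails, and we use the known sheeting theory only in balls that avoid $\Sigma$. By choosing a counterexample of least density, we arrange that the density excess is small and nonnegative at all nearby points of $\Sigma$. Section~\ref{sec:decay} shows that it decays. First, $V$ is close to a union of hyperplanes, with an error controlled by the square root of the density excess. Second, the density excess decays outside a set of codimension greater than one. Third, after cutting out that set we can separate $V$ according to the direction of its normal, and compute its mass accurately enough to obtain decay at every point. It follows that $V$ is a $C^{1,\alpha}$ graph whose sheets all touch along $\Sigma$. In Section~\ref{sec:frequency} we prove that a frequency function for the differences of the sheets is almost monotone. This makes a relatively open piece of $\Sigma$ rectifiable, which is a contradiction.

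Several ingredients have precedents. The use of pinching at several independent points comes from Naber and Valtorta \cite{NV17,NV20}. Lemma~\ref{lem:pinching} is in the spirit of Simon's estimates near cylindrical cones \cite{Sim93}, and Lemma~\ref{lem:constancy} is a version of Allard's constancy lemma \cite{All86}. An inequality resembling \eqref{eq:final-decay} is used by Bi \cite{Bi26} for surfaces of density two at infinity. Our frequency function is that of Almgren and of Garofalo and Lin \cite{GL86}, with polynomial weights as in \cite{Kuk00}. Simon and Wickramasekera \cite{SW16} applied the frequency method to the difference of two sheets. The stopping argument that controls the error terms is modelled on ``splitting before tilting'' in \cite{DLS16}, and the passage from frequency to rectifiability follows \cite{DMSV18}. The results that we use without proof, several of them from recent preprints, are stated in Section~\ref{sec:known}.

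Two questions are not settled here. We obtain $\sigma$-finiteness of $\cH^{n-2}$ on the singular set, but not local finiteness, which the formulation of the compactness problem in \cite{Bel25,WZ26} would require. Also, \eqref{eq:H} is a condition on tangent cones, and we do not treat the purely structural analogue of the hypothesis of \cite{Wic14}.

\section{Stable immersions and stationary graphs}

Throughout, $n\ge2$ and $U\subset\R^{n+1}$ is open. Balls in $\R^{n+1}$ are written $B_r(x)$ and balls in $\R^n$ are written $B^n_r(x)$. For an integral $n$-varifold $V$, we denote the density by $\Theta_V$ and a unit normal to the approximate tangent plane by $\nu$. We write $\mathcal S_m(V)$ for the set of points of $\spt\|V\|$ at which all tangent cones have spine of dimension at most $m$. For $Q$-valued maps we use the notation of \cite{Luc26b}: $\mathcal G$ is the metric of $\mathcal A_Q$, $j_1u$ is the first jet, $\mathbf v(u)$ is the graph varifold, and $u\in W^{2,2}$ means $j_1u\in W^{1,2}$.

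\subsection{Definitions and known results}\label{sec:known}

A point of $\spt\|V\|$ is \emph{regular} if near it $V$ is a finite integer sum of smooth embedded hypersurfaces without boundary, which may intersect. The other points of the support form $\sing V$. If $V$ is stationary, these local sheets are minimal, and they assemble into a proper minimal immersion into $U\setminus\sing V$ \cite[proof of Theorem~12, Step~1]{Luc26b}. A two-sided minimal immersion of $M$ is \emph{stable} if $\int_M|A|^2\varphi^2\le\int_M|\nabla\varphi|^2$ for all $\varphi\in C^1_c(M)$.

A relatively closed set $Z\subset U$ has \emph{zero $2$-capacity relative to $V$} if there are $\chi_j\in C^1(U;[0,1])$, equal to $1$ near $Z$, with $\int(\chi_j^2+|\nabla^V\chi_j|^2)\,d\|V\|\to0$.

\begin{definition}[The classes $\mathcal V(U)$ and $\mathcal W(U)$]
As in \cite{Luc26b}, $\mathcal V(U)$ consists of the integral $n$-varifolds $V$ in $U$ induced by a smooth, proper, two-sided stable minimal immersion into $U\setminus Z$, where $Z$ is relatively closed and has zero $2$-capacity relative to $V$.

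The class $\mathcal W(U)$ consists of the stationary integral $n$-varifolds $V$ in $U$ such that
\begin{enumerate}
\item[(S)] $V\mres(U\setminus\sing V)$ is induced by a smooth, proper, two-sided stable minimal immersion $\iota:M\to U\setminus\sing V$;
\item[(H)] $\cH^{n-1}(\sing V\cap\mathcal S_{n-1}(V))=0$.
\end{enumerate}
\end{definition}

Condition (H) is \eqref{eq:H}. We write $M\cap T$ for $\iota^{-1}(T)$.

A stationary varifold locally satisfies $\|V\|(B_r(x))\le Cr^n$, and this has two standard consequences. A compact $\cH^{n-1}$-null set can be cut off by functions with $\int(\chi+|D\chi|)\,d\|V\|$ arbitrarily small. A relatively closed set of $\sigma$-finite $\cH^{n-2}$-measure has zero $2$-capacity relative to $V$, by the proof of \cite[Theorem~4.16]{EG15} and countable subadditivity.

\begin{theorem}[Limits of stable immersions]\label{thm:limits}
Let $V_j\in\mathcal V(U)$ have locally uniformly bounded mass. A subsequence converges to a stationary integral varifold $V$ with the following properties.
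\begin{enumerate}
\item[(a)] $V$ satisfies \textup{(S)}, and $\dim_{\cH}\sing V\le n-2$.
\item[(b)] Suppose that $V$ has at $x$ a tangent cone with spine of dimension at least $n-2$, and let $\delta>0$. In arbitrarily small neighbourhoods of $x$, for large $j$, we have $V_j=\sum_a\mathbf v(u_{j,a})$. The $u_{j,a}$ are $q_a$-valued maps of class $C^{1,\alpha}\cap W^{2,2}$, with stationary graphs and slope at most $\delta$, over balls centred at $x$ in hyperplanes through $x$. The balls and the $q_a$ do not depend on $j$, and $u_{j,a}$ converges in $C^1$ to a $C^{1,\alpha}$ map whose first jet vanishes at $x$.
\end{enumerate}
\end{theorem}

Part (a) is the unconditional part of \cite[Theorem~12]{Luc26b}. Part (b) is Step~2 of its proof, and rests on \cite{Bel25} and \cite[Theorem~1.9]{WZ26}.

The \emph{branch set} $\mathcal B_u$ of a $Q$-valued map is the set of points near which $u$ is not a sum of $Q$ single-valued $C^1$ maps.

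\begin{theorem}[Dimension of the branch set]\label{thm:dimension}
Let $u\in C^{1,\alpha}_{\mathrm{loc}}(\Omega,\mathcal A_Q(\R))$ have stationary graph, where $\Omega\subset\R^n$ is open. Then $\dim_{\cH}\mathcal B_u\le n-2$, and off $\mathcal B_u$ the map is locally a sum of smooth solutions of the minimal surface equation. In particular, $\mathcal B_u$ is the projection of $\sing\mathbf v(u)$.
\end{theorem}

The bound is \cite[Theorem~5.7]{Luc26a}, which uses \cite{KMW26}. The second assertion is \cite[Theorem~1]{Luc26c}, because a continuous selection of a H\"older $Q$-valued map is H\"older.

For a measure $\mu$ on $\R^n$ and $1\le k<n$, put $D_\mu(x,r):=r^{-k-2}\inf_L\int_{B^n_r(x)}\dist(\cdot,L)^2\,d\mu$, where $L$ ranges over affine $k$-planes.

\begin{theorem}[Naber--Valtorta]\label{thm:NV}
\begin{enumerate}
\item[(a)] If $V$ is a stationary integral $n$-varifold, then $\mathcal S_{n-2}(V)$ is countably $(n-2)$-rectifiable \cite{NV20}.
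\item[(b)] There are $\delta_0(n)>0$ and $D_0(n)\ge1$ with the following property \cite[Theorems~3.3 and~3.4]{NV17}. Let $\mu$ be either $t^k\sum_i\delta_{z_i}$, with $t\le r$ and disjoint balls $B^n_t(z_i)$, or $\cH^k\mres E$ with $E$ Borel. Suppose that
\[
\int_{B_s^n(y)}\int_0^sD_\mu(x,\sigma)\,\frac{d\sigma}\sigma\,d\mu(x)\le\delta_0s^k\qquad\text{whenever }B_s^n(y)\subset B^n_{2r}.
\]
Then $\mu(B_r^n)\le D_0r^k$. In the second case, $E\cap B_r^n$ is countably $k$-rectifiable.
\end{enumerate}
\end{theorem}

We also need the analytic results of \cite{Luc26b}. Let $w\in W^{2,2}_{\mathrm{loc}}(\Omega,\mathcal A_Q(\R))$ and $G=Dw$. By \cite[Lemma~2]{Luc26b},
\begin{gather}
\int\sum_\ell DG^\ell:D[f\,\Phi(G^\ell)]=\int\sum_\ell\Delta w^\ell\,\dv[f\,\Phi(G^\ell)],\label{eq:outer}\\
\Bigl|\int|DG|^2\dv X-2\sum_{\ell,i,j}D_iG^\ell\cdot D_jG^\ell\,D_iX_j\Bigr|\le C\int|\Delta w||DG||DX|,\label{eq:inner}
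\end{gather}
for $f\in C^1_c(\Omega)$, $X\in C_c^1(\Omega;\R^n)$, and $\Phi\in C^1(\R^n;\R^n)$ with bounded derivative.

Call a locally Lipschitz map $u\in W^{2,2}_{\mathrm{loc}}(\Omega,\mathcal A_Q(\R))$ a \emph{small graph} if $\mathbf v(u)$ is stationary and $|Du|\le\delta$, where $\delta=\delta(n,Q)$ is sufficiently small. By \cite[Lemma~5 and Theorem~3]{Luc26b}, a small graph is $C^{1,\alpha}_{\mathrm{loc}}$ for some $\alpha(n,Q)>0$, and almost everywhere
\begin{equation}\label{eq:mse}
\sum_{i,j}g^{ij}(Du^\ell)D_{ij}u^\ell=0,\qquad (g^{ij}(p)):=(I+p\otimes p)^{-1}.
\end{equation}
Hence $|\Delta u|\le\delta^2|D^2u|$. With $\osc(x,r):=\sup_{y,y'\in B_r^n(x)}\mathcal G(Du(y),Du(y'))$, the same results give
\begin{equation}\label{eq:holder}
\osc(x,s)\le C\Bigl(\frac sr\Bigr)^\alpha\Bigl(r^{2-n}\int_{B_r^n(x)}|D^2u|^2\Bigr)^{1/2},\qquad s\le r/2.
\end{equation}
Finally, by \cite[Lemma~7]{Luc26b}, a locally Lipschitz map with $|Du|\le\delta$ belongs to $W^{2,2}_{\mathrm{loc}}$ if it has smooth minimal selections off a closed set of zero $2$-capacity.

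\subsection{Estimates relative to a union of hyperplanes}

\begin{lemma}[Trace inequality]\label{lem:trace}
Let $u$ be a small graph on $B_r^n(x)$. For $f\in W_0^{1,2}(B_r^n(x))$,
\begin{equation}\label{eq:trace}
\int f^2|D^2u|^2\le C\osc(x,r)^2\int|Df|^2.
\end{equation}
Moreover, $\osc(x,s)\le C(s/r)^\alpha\osc(x,r)$ for $s\le r$. Here $C=C(n,Q)$.
\end{lemma}

\begin{proof}
The values of $Du$ lie in the union of $Q$ closed balls of radius $\osc(x,r)$. Choose $\Phi$ so that, near each component of this union, $\Phi(Y)=Y-Y_0$ for some point $Y_0$ of that component. For smooth $f$, identity \eqref{eq:outer} with $f^2$ in place of $f$ gives
\[
\int f^2|D^2u|^2\le\int f^2|\Delta u|^2+C\osc(x,r)\int|f||Df||D^2u|.
\]
Absorption and approximation prove \eqref{eq:trace}. The last assertion follows from \eqref{eq:holder} and \eqref{eq:trace}.
\end{proof}

If $\ell_1,\dots,\ell_N$ are affine functions on $\R^n$, then
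\begin{equation}\label{eq:remez}
\min_i\bigl(|\ell_i(0)|+s|D\ell_i|\bigr)\le C(n,N)\,s^{-n}\int_{B_s^n}\min_i|\ell_i|.
\end{equation}
Indeed, the set where $|\ell_i|<t(|\ell_i(0)|+s|D\ell_i|)$ occupies a fraction at most $C(n)t$ of the ball.

The constant in the next lemma does not depend on the angles between the hyperplanes.

\begin{lemma}[Height controls tilt]\label{lem:whitney}
Given $N$ and $\Lambda$, there are $\eps_1>0$ and $C$, depending only on $n,N,\Lambda$, with the following property. Let $V\in\mathcal V(B_1)$ have mass at most $\Lambda$. Suppose that $\int\dist(x,P^0)\,d\|V\|\le\eps_1$, where $P^0$ is a union of at most $N$ affine hyperplanes parallel to a common $(n-1)$-plane. Suppose that $0$ is regular, and let $\nu$ be a unit normal at $0$ to one of the sheets. Then, for any affine hyperplanes $P_1,\dots,P_N$ with unit normals $e_i$,
\[
\min_i\bigl(\dist(0,P_i)+\dist(\nu,\{\pm e_i\})\bigr)\le C\int\dist\Bigl(x,\bigcup_iP_i\Bigr)\,d\|V\|.
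\]
\end{lemma}

\begin{proof}
Suppose that $V_j$ is a counterexample with $\eps_1=1/j$ and $C=j$. A subsequence converges to a stationary varifold whose tangent planes contain a fixed $(n-1)$-plane. Its tangent cones are invariant along that plane. By Theorem~\ref{thm:limits}(b), for large $j$ the given normal is a normal at $0$ of a small graph $u$ with $\mathbf v(u)\le V_j$. Its domain $B_\rho^n$ and its multiplicity $Q$ may be taken independent of $j$. It therefore suffices to prove the estimate for such a graph, with $C=C(n,N,Q,\rho)$.

Let $h$ be the integral on the right, and let $F=\{\pm e_1,\dots,\pm e_N\}$. Let $(t,p)$ be a value of $j_1u(\xi)$, and let $\nu_p$ be the corresponding normal. Integrate a continuous selection of $j_1u$ along segments. For $|\xi'-\xi|<s\le\rho-|\xi|$, we find a value of $u(\xi')$ within $Cs\osc(\xi,s)$ of $t+p\cdot(\xi'-\xi)$. Apply \eqref{eq:remez} to the signed distances from the $P_i$, restricted to this tangent disc. We get
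\begin{equation}\label{eq:disc}
\min_i\bigl(s^{-1}\dist((\xi,t),P_i)+\dist(\nu_p,\{\pm e_i\})\bigr)\le C\osc(\xi,s)+Cs^{-n-1}h.
\end{equation}
Let $m(\xi)$ be the largest of the numbers $\dist(\nu_p,F)$ at $\xi$. The components of the closed $\sigma$-neighbourhood of $F$ have diameter at most $C\sigma$. Since $Du$ is continuous, it follows that $\osc(\xi,r)\le C\sup_{B_r^n(\xi)}m$.

Set $m_*:=\sup_\xi(\rho-|\xi|)^{n+1}m(\xi)<\infty$. Take $r=(\rho-|\xi|)/2$ and $s=\lambda r$ in \eqref{eq:disc}. Lemma~\ref{lem:trace} gives $m_*\le C\lambda^\alpha m_*+C\lambda^{-n-1}h$. For small $\lambda$ this yields $m_*\le Ch$. Hence $\osc(0,\rho/2)\le Ch$, and \eqref{eq:disc} at $\xi=0$ concludes the proof.
\end{proof}

\section{Decay of the density excess}\label{sec:decay}

For $V\in\mathcal W(U)$, let $\Sigma(V)$ be the set of points having no neighbourhood in which $\sing V$ is countably $(n-2)$-rectifiable. It is a relatively closed subset of $\sing V$. The set $\sing V\setminus\Sigma(V)$ is countably $(n-2)$-rectifiable. Therefore $V$ restricts to an element of $\mathcal V(U')$ for every open $U'\subset U\setminus\Sigma(V)$.

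In this section we fix $\theta\in\frac12\mathbb N$ and consider $V\in\mathcal W(U)$ such that
\[
\Theta_V\ge\theta\quad\text{on }\Sigma:=\Sigma(V).
\]
Constants depend only on $n$ and $\theta$ unless otherwise indicated. Integrals over subsets of $\R^{n+1}$ are taken with respect to $\|V\|$, and all balls are compactly contained in $U$.

Let $\phi(t)=c\exp(-1/(1-t))$ for $t<1$ and $\phi(t)=0$ for $t\ge1$, where $\int_{\R^n}\phi(|\xi|^2)\,d\xi=1$. Note that $\phi\le-\phi'$ on $[0,\infty)$. The \emph{density excess} at $z\in\Sigma$ is
\[
\sW(z,r):=r^{-n}\int\phi\Bigl(\frac{|x-z|^2}{r^2}\Bigr)-\theta.
\]
The monotonicity formula reads
\begin{equation}\label{eq:monotonicity}
r\,\partial_r\sW(z,r)=-2r^{-n-2}\int\phi'\Bigl(\frac{|x-z|^2}{r^2}\Bigr)|(x-z)\cdot\nu|^2.
\end{equation}
Thus $\sW$ is nonnegative and nondecreasing in $r$, and
\begin{equation}\label{eq:drop}
r^{-n-2}\int_{B_r(z)}|(x-z)\cdot\nu|^2\le C\bigl(\sW(z,3r)-\sW(z,2r)\bigr).
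\end{equation}
For $x\in\spt\|V\|$, let $d(x):=\dist(x,\Sigma)$, choose a nearest point $z_x\in\Sigma$, and set
\[
\sD(x,r):=\sum_{i\ge0:\ 2^{-i}r\ge d(x)}\sW(z_x,2^{-i}r)^{1/2}.
\]
This is also nondecreasing in $r$.

\subsection{Approximation by a union of hyperplanes}

Let $N=N(n,\theta)\ge2\theta$ be an integer, which will be determined by a mass bound in Step~3 of Lemma~\ref{lem:approximation}. Let $\mathcal F$ be the family of nonempty sets $F=-F\subset\mathbb S^n$ with at most $2N$ elements. We call $F$ \emph{cylindrical} if it lies in a two-dimensional subspace. Set
\[
g_F(x):=\min_{e\in F}|e\cdot x|,\qquad \sh(z,r;F):=r^{-n-1}\int g_F(x-z)\,\phi\Bigl(\frac{|x-z|^2}{r^2}\Bigr).
\]

\begin{lemma}[Change of scale]\label{lem:drift}
If $z\in\Sigma$, $\sW(z,r)\le1$, $F\in\mathcal F$ and $r/2\le s\le r$, then
\[
|\sh(z,r;F)-\sh(z,s;F)|\le C\,\sW(z,r)^{1/2}.
\]
\end{lemma}

\begin{proof}
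Take $z=0$. Approximate $g_F$ by $1$-homogeneous functions $g$ that are smooth off the origin and have $|Dg|\le2$. Write $\phi$ and $\phi'$ for their values at $|x|^2/t^2$. Stationarity for the field $g\phi\,x$ gives
\[
t\frac d{dt}\Bigl(t^{-n-1}\int g\phi\Bigr)=-t^{-n-1}\int\Bigl(\phi\,(Dg\cdot\nu)(x\cdot\nu)+2t^{-2}g\,\phi'\,(x\cdot\nu)^2\Bigr).
\]
By \eqref{eq:monotonicity}, the right side is bounded in absolute value by $C(t\partial_t\sW)^{1/2}+Ct\partial_t\sW$. Integrate over $[s,r]$ with respect to $dt/t$.
\end{proof}

\begin{lemma}[Pointwise control of the normal]\label{lem:pointwise}
There is $\eps_2>0$ with the following property. Let $z\in\Sigma$ and $\sW(z,r)\le1$, and suppose that $\sh(z,r;F^0)\le\eps_2$ for some cylindrical $F^0$. Let $x$ be a regular point or a point of $\Sigma$, at which $V$ has an approximate tangent plane. If $z_x=z$ and $4d(x)\le r$, then for every $F\in\mathcal F$
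\[
\dist(\nu(x),F)+r^{-1}|(x-z)\cdot\nu(x)|\le C\bigl(\sh(z,r;F)+\sD(x,r)\bigr).
\]
\end{lemma}

\begin{proof}
The left side is at most $3$, so we may assume $\sD(x,r)\le\eps_2$. Suppose that $d=d(x)>0$. Since $B_d(x)\subset B_{2d}(z)$, Lemma~\ref{lem:drift} gives
\[
d^{-n-1}\int_{B_d(x)}g_F(\cdot-z)\le C\sh(z,4d;F)\le C\bigl(\sh(z,r;F)+\sD(x,r)\bigr).
\]
For $F=F^0$ the right side is at most $C\eps_2\le\eps_1$. Since $V\in\mathcal V(B_d(x))$, Lemma~\ref{lem:whitney} applies after rescaling and gives the claim. If $x=z$, then \eqref{eq:remez} gives $\dist(\nu(x),F)\le C\lim_{s\to0}\sh(z,s;F)$, and we use Lemma~\ref{lem:drift} again.
\end{proof}

For $z\in\Sigma$, put
\[
\omega(z,r):=\sup_{z'\in\Sigma\cap B_r(z)}\sW(z',r)^{1/2}.
\]
We say that $(z,r)$ is \emph{$\eps$-admissible} if $B_{2r}(z)\Subset U$, $\omega(z,r)\le\eps$, and there is a cylindrical $F^0$ such that $\sh(z',r;F^0)\le\eps$ for all $z'\in\Sigma\cap B_r(z)$. We always take $\eps\le\min\{\eps_2,1/2\}$.

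By scaling, we may work with the pair $(0,R)$, where $R:=128$. We then write $\omega:=\omega(0,R)$ and
\[
\se(F):=\sh(0,R;F)+\sup\{|e\cdot z|:e\in F,\ z\in\Sigma\cap B_{32}\}.
\]
For $z\in\Sigma\cap B_{32}$ we have $\sh(z,R/2;F)\le C\se(F)$ and $|z\cdot\nu|\le\se(F)+32\dist(\nu,F)$. Hence, if $(0,R)$ is admissible, Lemmas~\ref{lem:drift} and~\ref{lem:pointwise} give
\begin{equation}\label{eq:pointwise}
\dist(\nu(x),F)+|x\cdot\nu(x)|\le C\bigl(\se(F)+\sD(x,R)\bigr)\qquad\text{for $\|V\|$-a.e. }x\in B_{16}.
\end{equation}

\begin{lemma}[Approximation]\label{lem:approximation}
If $\eps$ is sufficiently small and $(0,R)$ is $\eps$-admissible, then $\se(F)\le C\omega$ for some $F\in\mathcal F$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of examples with $\eps\to0$ and $\omega/\se\to0$, where $\se:=\min_{\mathcal F}\se(F)>0$. We omit the index and pass to subsequences freely. It suffices to find $F\in\mathcal F$ with
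\begin{equation}\label{eq:goal}
\sup\{|e\cdot z|:e\in F,\ z\in\Sigma\cap B_{32}\}+\int_{B_1}g_F=o(\se).
\end{equation}
Indeed, Lemma~\ref{lem:drift} then gives $\se(F)=o(\se)$, a contradiction.

\medskip\noindent
\emph{Step 1: approximate symmetries.}
The sets $\Sigma\cap\overline B_{16}$ converge in the Hausdorff distance. Choose a basis of the linear span of the limit, consisting of points of the limit, and approximate it by points of $\Sigma$. After rotations tending to the identity, these points span a fixed subspace $L$, and $\Sigma\cap\overline B_{16}$ lies within $o(1)$ of $L$. By \eqref{eq:drop},
\begin{equation}\label{eq:symmetries}
\int_{B_{10}}|x\cdot\nu|^2+|z\cdot\nu|^2+|\pi_L\nu|^2\le C\omega^2\qquad\text{for all }z\in\Sigma\cap B_{32}.
\end{equation}
Here and in the rest of this proof, $C$ may depend on the sequence but not on the index. If $\dim L\ge n$, take $F=\{\pm e\}$ with $e^\perp\subset L$. Then $\int_{B_{10}}\dist(\nu,F)^2\le C\omega^2$, and \eqref{eq:goal} follows from \eqref{eq:symmetries}.

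Assume from now on that $\dim L\le n-1$. Write $x=(x',y)\in L^\perp\times L$, and set
\[
T_k:=\{2^{-k}<|x'|<k+2,\ |y|<k+2\},\qquad 0\le k\le4.
\]
Then $T_4\subset B_9$, and eventually $d\ge1/20$ on $T_4$. So $V\in\mathcal V(T_4)$ and $\sD(\cdot,R)\le C\omega$ there. On each component of $M\cap T_4$ fix a value $p$ of the normal. Using connectedness, \eqref{eq:pointwise}, and Lemma~\ref{lem:pointwise} with $F=F^0$, we obtain
\begin{equation}\label{eq:component}
|\nu-p|\le C\min\{\se,\eps\}\qquad\text{on }M\cap T_4.
\end{equation}

\medskip\noindent
\emph{Step 2: the curvature is $o(\se)$.}
In $T_4$ the singular set has zero capacity. Thus $|A|\in L^2_{\mathrm{loc}}$ by stability, and capacity cutoffs justify the following integrations by parts. We write $A(Y)$ for the shape operator applied to the tangential part of $Y$. Since $\Delta(1-\nu\cdot p)=|A|^2\nu\cdot p\ge|A|^2/2$,
\begin{equation}\label{eq:bochner}
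\int_M|A|^2\psi^2\le4\int_M|\nu-p|\,|\psi|\,|A(\nabla\psi)|
\end{equation}
for bounded $\psi\in W^{1,2}(M)$ supported over a compact subset of $T_4$. In particular, $\int|A|^2\psi^2\le\frac12\int|\nabla\psi|^2$ eventually.

Let $f$ be one of the Jacobi fields $x\cdot\nu$ or $\tau\cdot\nu$, where $\tau\in L$ is a unit vector. For a cutoff $\chi$ we have $\int|\nabla(\chi f)|^2=\int|A|^2\chi^2f^2+\int f^2|\nabla\chi|^2$. Absorbing the first term on the right and using \eqref{eq:symmetries}, we get $\int_{M\cap T_3}|\nabla f|^2\le C\omega^2$. This says that $A(x)$ and $A(\tau)$ have norm at most $C\omega$ in $L^2(M\cap T_3)$.

Now take $\psi=\psi(|x'|,y)$ in \eqref{eq:bochner}, supported in $T_3$ and equal to $1$ on $T_2$. Its gradient is a bounded combination of $x$ and vectors of $L$. Hence
\[
\int_{M\cap T_2}|A|^2\le C\se\,\omega=o(\se^2).
\]

\medskip\noindent
\emph{Step 3: choice of the hyperplanes.}
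In $B_R$ the limit varifold is supported in hyperplanes containing a common $(n-1)$-plane. So Theorem~\ref{thm:limits}(b) applies at every point of its support in $\overline T_1$. By a finite covering and \eqref{eq:holder}, the normals of $M\cap T_1$ lie in a bounded number of balls of radius $o(\se)$. Therefore $\nu$ has oscillation $o(\se)$ on each component of $M\cap T_1$.

Each component induces a stationary varifold in $T_1$, since the singular set is $\cH^{n-1}$-null there. By monotonicity, a component that meets $T_0$ has mass at least $c(n)$. The mass of $B_9$ is at most $C(n)(\theta+1)$, so the number of these components is bounded in terms of $n$ and $\theta$. We fix $N$ larger than this bound. There is at least one such component, because by \eqref{eq:symmetries} the limit agrees in $B_{10}$ with a nonzero cone invariant along $L$.

Let $F$ consist of one normal from each of these components, together with the opposite vectors. By \eqref{eq:symmetries} and the lower mass bound, $|e\cdot z|=o(\se)$ uniformly for $e\in F$ and $z\in\Sigma\cap B_{32}$. In particular $|\pi_Le|=o(\se)$. Thus $g(x):=g_F(x')$ differs from $g_F$ by $o(\se)$ on $B_{10}$. Moreover $g\le|x'\cdot\nu|+o(\se)$ almost everywhere on $T_0$, so $\int_{T_0}g=o(\se)$.

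Finally, let $\chi\ge0$ equal $1$ on $[0,1]$ and vanish on $[2,\infty)$. Test stationarity with a smooth approximation of $g(x)\chi(|x'|)\chi(|y|)\,x'$. Since $\dv_Vx'\ge0$ and $x'\cdot Dg=g$, we find
\[
\int_{B_1}g\le C\int_{T_0}g+C\int_{B_3}|x'\cdot\nu|=o(\se).
\]
This proves \eqref{eq:goal}.
\end{proof}

\subsection{Decay outside a small set}

\begin{lemma}[Approximate constancy]\label{lem:constancy}
\begin{enumerate}
\item[(a)] Let $B\subset\R^n$ be a ball, and let $\chi\in C_c^\infty(B)$ have integral $1$. Suppose that $q\in L^1(B)$ is integer valued and $|\int q\dv Y|\le\kappa\|DY\|_\infty$ for all $Y\in C_c^\infty(B;\R^n)$. Then $\dist(\int\chi q,\mathbb Z)\le C(B,\chi)\kappa$.
\item[(b)] Let $f\ge0$ on $B^n_{3/2}$, with $\|f\|_{L^1}\le\Lambda$. Suppose that $Df=\dv\sigma+b$, where $|\sigma|\le\tau f$ and $\|b\|_{L^1}\le\tau$. Put $s:=2n/(2n-1)$. If $\tau\le\tau_0(n)$, there is an integer $q$ with
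\[
\int_{B_1^n}|f-q|\le C(n,\Lambda)\tau^s+3\int_{B_1^n}\dist(f,\mathbb Z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal T:=\Delta^{-1}\dv\dv$. This operator is of weak type $(1,1)$ and is bounded on $L^s$.

(a) By Hahn--Banach, $Dq=\dv\sigma$ for a matrix-valued measure on $B$ of mass at most $C\kappa$. Thus $h:=q-\mathcal T\sigma$ is harmonic in $B$. Put $c:=\int\chi q$. If $\psi\in C_c^\infty(B)$ has integral $1$, then $\psi-\chi$ is the divergence of a test field, so $\int\psi q=c+O(\kappa)$. Taking for $\psi$ the translates of a radial function, we get $|h-c|\le C\kappa$ on the concentric ball of half the radius. Apply the weak type inequality to the mollifications of $\sigma$. It shows that every sufficiently fine mollification of $q$ is within $C\kappa$ of $c$ on at least half of this ball. Hence $q$ itself takes a value within $C\kappa$ of $c$.

(b) For the $L^s$ estimates we may mollify, which preserves the hypotheses on a slightly smaller ball. For a cutoff $\chi$ equal to $1$ on $B_1^n$,
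\[
\chi f=\mathcal T(\chi\sigma)+\Delta^{-1}\dv(\chi b+fD\chi-\sigma D\chi).
\]
Since $s<n/(n-1)$, this gives $\|\chi f\|_{L^s}\le C(n)\tau\|\chi f\|_{L^s}+C(n,\Lambda)$, and the first term is absorbed. Let $c$ be the mean of $f$ on $B_1^n$. Since $L^1\subset W^{-1,s}$, Ne\v cas' inequality gives
\[
\|f-c\|_{L^s(B_1^n)}\le C\|Df\|_{W^{-1,s}(B_1^n)}\le C\tau.
\]
Let $q$ be an integer nearest to $c$. Where $|f-c|\le1/4$ we have $|f-q|\le3\dist(f,\mathbb Z)$. Elsewhere $|f-q|\le C|f-c|^s$.
\end{proof}

Points $z_0,\dots,z_{n-1}$ are \emph{$t$-independent} if each $z_i$, $i\ge1$, has distance at least $t$ from the affine span of the preceding ones.

\begin{lemma}[Pinching at $n$ points]\label{lem:pinching}
Let $z_0,\dots,z_{n-1}\in\Sigma$ be $\rho r$-independent points in a ball of radius $r$, with $\sW(z_0,r)\le1/4$. Then
\[
\sW(z_0,r)\le C(n,\rho)\sum_{i=0}^{n-1}\bigl(\sW(z_i,12r)-\sW(z_i,r)\bigr).
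\]
\end{lemma}

\begin{proof}
Take $z_0=0$ and $r=1$. Let $L$ be the span of the $z_i$, and write $x=(x',y)\in\R^2\times L$. By \eqref{eq:drop},
\[
\kappa:=\int_{B_2}|x'\cdot\nu|^2+|\pi_L\nu|^2
\]
is bounded by the right side of the asserted inequality. Since $\theta\in\frac12\mathbb Z$ and $\sW(0,1)\le1/4$, it is enough to show that $\int\phi(|x|^2)$ is within $C\kappa$ of $\frac12\mathbb Z$.

Let $P(x):=(|x'|,y)\in\R\times L\cong\R^n$ and $\nu^*:=DP\,\nu=(x'\cdot\nu/|x'|,\pi_L\nu)$. A field $Y=(Y_1,Y_L)$ on $\R^n$ lifts to $X:=Y_1(P)\,x'/|x'|+Y_L(P)$, and
\begin{equation}\label{eq:lift}
\dv_VX=(\dv Y)(P)+\frac{Y_1(P)}{|x'|}|\nu^*|^2-\nu^*\cdot DY(P)\,\nu^*.
\end{equation}
Fix a ball $B\Subset B_1^n\cap\{\xi_1>0\}$ and $\chi\in C_c^\infty(B)$ with integral $1$. Extend $\phi(|\xi|^2)-\frac12\chi(\xi)$ evenly from $\{\xi_1>0\}$. The extension is smooth and has integral zero, so it equals $\dv Y$ for some $Y\in C_c^\infty(B_2^n;\R^n)$. We may take $Y_1$ odd and $Y_L$ even in $\xi_1$. Then $X$ is $C^1$, and
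\[
Y_1/\xi_1-D_1Y_1=O(\xi_1^2),\qquad |D_yY_1|+|D_1Y_L|=O(|\xi_1|).
\]
So the sum of the last two terms of \eqref{eq:lift} is $O(|x'\cdot\nu|^2+|\pi_L\nu|^2)$. Stationarity gives
\[
\int\phi(|x|^2)=\frac12\int\chi(P(x))+O(\kappa).
\]
The tangential Jacobian of $P$ is $(1-|\nu^*|^2)^{1/2}$. By the area formula, $P_\#\|V\|$ differs on $B$ from $q\,d\xi$ by at most $C\kappa$ in total variation, where $q$ is the integer-valued multiplicity of $P$. Applying \eqref{eq:lift} to fields supported in $B$, we get $|\int q\dv Y|\le C\kappa\|DY\|_\infty$. Lemma~\ref{lem:constancy}(a) concludes the proof.
\end{proof}

\begin{lemma}[The exceptional sets]\label{lem:covering}
There are $\rho,\gamma\in(0,1)$ with the following property. Let $(0,R)$ be admissible, and put $r_k:=\rho^kR$. For $k\ge1$, the set
\[
E_k:=\{z\in\Sigma\cap B_R:\ \sW(z,r_k)>\gamma^{k/6}\omega^2\}
\]
can be covered by $C\rho^{k(5/4-n)}$ balls of radius $r_k$.
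\end{lemma}

\begin{proof}
We choose $\rho\le1/12$ at the end. Given $\rho$, take $\gamma$ so close to $1$ that $nC(n,\rho)(1-\gamma)<\gamma$. For $z\in E_k$ and $0\le i\le k$, define an integer $j_i$ by
\[
\gamma^{j_i+1}\omega^2<\sW(z,r_i)\le\gamma^{j_i}\omega^2.
\]
Then $0\le j_0\le\dots\le j_k<k/6$. There are at most $2^{2k+1}$ such sequences. Fix one, and let $E$ be the corresponding subset of $E_k$.

Suppose that $i\ge1$ and $j_{i-1}=j_i$. By Lemma~\ref{lem:pinching} and the choice of $\gamma$, no ball of radius $r_i$ contains $n$ points of $E$ that are $\rho r_i$-independent. The part of $E$ in such a ball therefore lies within $r_{i+1}$ of an affine $(n-2)$-plane. It is covered by $C_n\rho^{2-n}$ balls of radius $r_{i+1}$. For the other indices $i$, of which there are at most $1+k/6$, we use the trivial bound $C_n\rho^{-n-1}$.

Altogether, $E_k$ is covered by $2(4C_n)^k\rho^{(2-n)k-3-k/2}$ balls of radius $r_k$. Choose $\rho$ so that $4C_n\le\rho^{-1/4}$.
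\end{proof}

\subsection{The decay theorem}

Hypothesis (H) enters through the next lemma. We call $\zeta:B_2\to[0,1]$ an \emph{allowed cutoff} if the following two conditions hold.
\begin{enumerate}
\item $\zeta=\prod_k\xi_k$, where the $\xi_k:B_2\to[0,1]$ are smooth, the sets $\{\xi_k<1\}$ form a locally finite family in $B_2\setminus\Sigma$, and $\sum_k\int_{\{\xi_k<1\}}(1+|D\xi_k|)<\infty$.
\item $\sD(x,r)\to0$ as $r\to0$, uniformly on $\spt\|V\|\cap\{\zeta>0\}$.
\end{enumerate}
The tangential gradients of the partial products converge in $L^1(\|V\|)$, and we denote the limit by $\nabla^V\zeta$. At almost every point only finitely many factors differ from $1$. Hence $\nabla^V\zeta=0$ almost everywhere on $\{\zeta=0\}$.

\begin{lemma}[Separation by the normal]\label{lem:separation}
Let $(0,R)$ be admissible and let $\zeta$ be an allowed cutoff. Let $O=-O\subset\mathbb S^n$ be open, and suppose that $\nu$ lies in a fixed compact subset of $O$ almost everywhere on $\{\zeta>0\}$. Let $X(x,\nu)$ be a smooth field on $B_2\times O$ that is compactly supported in $x$, and is even and locally constant in $\nu$. Then
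\begin{equation}\label{eq:separation}
\int_{\{\zeta>0\}}\zeta\,\dv_VX+X\cdot\nabla^V\zeta=0,
\end{equation}
where the divergence acts only on the variable $x$.
\end{lemma}

\begin{proof}
We first take $X$ supported in a small neighbourhood of a point $z$. If $z$ is regular, then $\zeta X(\cdot,\nu)$ is smooth on each local sheet, and \eqref{eq:separation} follows from the minimality of the sheets.

Next let $z\in\Sigma$, and suppose that the rescalings of $V$ about $z$ by factors $s_i\to0$ converge to a multiple of $e^\perp$. The supports converge too, so $\sh(z',s_i;\{\pm e\})\to0$ uniformly for $z'\in\Sigma\cap B_{s_i}(z)$. By Lemma~\ref{lem:pointwise} and condition~2, the essential supremum of $\dist(\nu,\{\pm e\})$ on $B_{s_i/4}(z)\cap\{\zeta>0\}$ tends to zero. For large $i$, either this set is null or $X(x,\nu(x))=X(x,e)$ almost everywhere on it. In the second case, apply the stationarity of $V$ to $X(\cdot,e)$ multiplied by the partial products of $\zeta$, and pass to the limit. This gives \eqref{eq:separation} near $z$.

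The points having no neighbourhood in which \eqref{eq:separation} holds form a closed set. We have shown that it is contained in $(\sing V\setminus\Sigma)\cup(\sing V\cap\mathcal S_{n-1}(V))$, so it is $\cH^{n-1}$-null. Since $X$ is bounded on the relevant set of normals, a partition of unity and a cutoff of this null set finish the proof.
\end{proof}

\begin{theorem}[Decay]\label{thm:decay}
There are $\eps,\lambda\in(0,1)$, depending only on $n$ and $\theta$, such that every $\eps$-admissible pair $(z,r)$ satisfies
\[
\sW(z,r/R)\le\lambda^2\,\omega(z,r)^2.
\]
\end{theorem}

\begin{proof}
Take $(z,r)=(0,R)$. We may assume $\omega>0$.

\medskip\noindent
\emph{Step 1: locally constant approximations of the normal.}
Let $F$ be given by Lemma~\ref{lem:approximation}, and let $r_k,E_k$ be as in Lemma~\ref{lem:covering}. Choose smooth cutoffs $\xi_k$ that vanish where $\dist(\cdot,E_k)\le r_k$, equal $1$ where $\dist(\cdot,E_k)\ge2r_k$, and satisfy $|D\xi_k|\le C/r_k$. For $m\ge1$ put $\zeta_m:=\prod_{k\ge m}\xi_k$. Then $\zeta_m\le\zeta_{m+1}$, and Lemma~\ref{lem:covering} gives
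\begin{equation}\label{eq:cutoff}
\int_{B_2}(1-\zeta_m)+|\nabla^V\zeta_m|\le C\sum_{k\ge m}\rho^{k(5/4-n)}r_k^{n-1}\le C\rho^{m/4}.
\end{equation}
If $\zeta_m(x)>0$, $k\ge m$ and $r_k\ge d(x)$, then $z_x\notin E_k$. Therefore, on $\{\zeta_m>0\}$,
\[
\sD(x,R)\le Cm\omega,\qquad \sD(x,r_k)\le C\gamma^{k/12}\omega\quad(k\ge m).
\]
So $\zeta_m$ is an allowed cutoff. By \eqref{eq:pointwise}, there is $C_0$ such that
\[
\dist(\nu,F)+|x\cdot\nu|\le t_m:=C_0m\omega\qquad\text{a.e. on }\{\zeta_m>0\}.
\]
Let $m_*$ be the least integer with $\rho^{m_*/4}\le\omega^4$. Then $t_*:=t_{m_*}\le C\omega|\log\omega|$ is small. For $m\le m_*$, let $O_m$ be the open $2t_m$-neighbourhood of $F$ in $\mathbb S^n$. Its components have diameter at most $Ct_m$. Choose an odd, locally constant map $p_m:O_m\to F$ that sends each component to one of its points. We write $p_m$ also for $p_m(\nu(x))$. Almost everywhere on $\{\zeta_m>0\}$,
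\begin{equation}\label{eq:pm}
|\nu-p_m|+|x\cdot p_m|+|x\cdot\nu|\le Ct_m.
\end{equation}
From now on $\phi$ and $\phi'$ are evaluated at $|x|^2$ unless an argument is shown. Define
\[
a_m:=\int\zeta_m\,\phi'\,(x\cdot\nu)(x\cdot p_m).
\]

\medskip\noindent
\emph{Step 2: computation of the mass.}
Write $\zeta=\zeta_{m_*}$ and $p=p_{m_*}$, and let $\pi_p$ be the projection onto $p^\perp$. We have
\[
\dv_V\bigl(\phi\,(x\cdot p)p\bigr)=\phi\,\bigl(1-(\nu\cdot p)^2\bigr)+2\phi'\,(x\cdot p)\bigl(x\cdot p-(x\cdot\nu)(\nu\cdot p)\bigr).
\]
Also $|\pi_px|^2=|x|^2-(x\cdot p)^2$. Taylor expansion and \eqref{eq:pm} give, on $\{\zeta>0\}$,
\[
\phi=\phi(|\pi_px|^2)\,\nu\cdot p+\tfrac12\dv_V\bigl(\phi\,(x\cdot p)p\bigr)+\phi'\,(x\cdot\nu)(x\cdot p)+O(t_*^4).
\]
Multiply by $\zeta$ and integrate. By Lemma~\ref{lem:separation} and \eqref{eq:cutoff},
\begin{equation}\label{eq:mass}
\theta+\sW(0,1)=\int_{B_2}\zeta\,\phi(|\pi_px|^2)\,\nu\cdot p+a_{m_*}+O(t_*^4).
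\end{equation}

Consider the contribution to this integral from one pair $\pm O'$ of components of $O_{m_*}$. On it the hyperplane $p^\perp\cong\R^n$ is constant. Define $f$ on $B_{3/2}^n$ by
\[
f\,d\xi=(\pi_p)_\#\bigl(\zeta\,(\nu\cdot p)\,\|V\|\mres(B_2\cap\{\nu\in\pm O'\})\bigr).
\]
With $1$ in place of $\zeta$, this density would be integer valued by the area formula. So $\int\dist(f,\mathbb Z)\le C\omega^4$.

For $Y\in C_c^\infty(B_{3/2}^n;p^\perp)$, apply Lemma~\ref{lem:separation} to the field that equals $Y(\pi_px)\chi(x\cdot p)$ for $\nu\in\pm O'$ and is zero otherwise. Here $\chi$ is an even cutoff that is supported in $[-\frac12,\frac12]$ and equals $1$ on $[-\frac14,\frac14]$. By \eqref{eq:pm}, the tangential divergence of this field is $\dv Y-\pi_p\nu\cdot DY\,\pi_p\nu$. Hence $Df=\dv\sigma+b$, with $|\sigma|\le Ct_*^2f$ and $\|b\|_{L^1}\le C\omega^4$.

By Lemma~\ref{lem:constancy}(b), $\int f\,\phi(|\xi|^2)\,d\xi$ is within $Ct_*^{2s}$ of an integer, where $s=2n/(2n-1)>1$. There are at most $N$ pairs of components. Since $\dist(\theta+\sW(0,1),\mathbb Z)\ge\sW(0,1)$, identity \eqref{eq:mass} gives
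\begin{equation}\label{eq:top}
\sW(0,1)\le|a_{m_*}|+C(\omega|\log\omega|)^{2s}.
\end{equation}

\medskip\noindent
\emph{Step 3: comparison of consecutive levels.}
For $m<m_*$, the field
\[
X:=\phi\,\bigl((x\cdot p_{m+1})p_m-(x\cdot p_m)p_{m+1}\bigr)
\]
is even and locally constant in $\nu\in O_m$. It is a radial function times an infinitesimal rotation. Therefore, on $\{\zeta_m>0\}$,
\[
\begin{aligned}
\dv_VX&=-2\phi'\,(x\cdot\nu)\bigl((x\cdot p_{m+1})(\nu\cdot p_m)-(x\cdot p_m)(\nu\cdot p_{m+1})\bigr)\\
&=-2\phi'\,(x\cdot\nu)\,x\cdot(p_{m+1}-p_m)+O(t_m^4).
\end{aligned}
\]
By \eqref{eq:pm}, the tangential part of $X$ is $O(t_m^2)$. Lemma~\ref{lem:separation} and \eqref{eq:cutoff} thus give
\[
|a_{m+1}-a_m|\le Ct_m^2\rho^{m/4}+Ct_m^4.
\]
The first term also covers the change from $\zeta_m$ to $\zeta_{m+1}$.

\medskip\noindent
\emph{Step 4: conclusion.}
By \eqref{eq:drop}, $\int_{B_1}|x\cdot\nu|^2\le C(\omega^2-\sW(0,1))$. Hence $|a_m|\le Cm\omega(\omega^2-\sW(0,1))^{1/2}$. Combining this with Step~3 and \eqref{eq:top}, we get for every $m\le m_*$
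\begin{equation}\label{eq:final-decay}
\sW(0,1)\le Cm\,\omega\bigl(\omega^2-\sW(0,1)\bigr)^{1/2}+C\omega^2\sum_{k\ge m}k^2\rho^{k/4}+C(\omega|\log\omega|)^{2s}.
\end{equation}
Fix $m$ so that the second term is at most $\omega^2/8$. Then take $\eps$ so small that $m\le m_*$ and the third term is at most $\omega^2/8$. If $\sW(0,1)\ge\omega^2/2$, inequality \eqref{eq:final-decay} gives $\omega^2-\sW(0,1)\ge\omega^2/(4Cm)^2$. In either case the theorem follows.
\end{proof}

\section{A frequency function for stationary graphs}\label{sec:frequency}

In this section all balls lie in $\R^n$, and we drop the superscript.

\begin{theorem}[The set where all sheets touch]\label{thm:touching}
Let $u\in C^{1,\alpha}(B_1,\mathcal A_Q(\R))$ have stationary graph, with $Du(0)=Q\llbracket0\rrbracket$. Let $K\subset\mathcal B_u$ be a relatively closed set that contains $0$ and on which the $Q$ values of $j_1u$ coincide. Suppose that $\mathcal B_u\setminus K$ is countably $(n-2)$-rectifiable. Then some nonempty relatively open subset of $K$ is countably $(n-2)$-rectifiable.
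\end{theorem}

\begin{proof}
After rescaling, the slope of $u$ is as small as we wish. Constants may depend on $u$. By Theorem~\ref{thm:dimension}, the sheets are smooth off $\mathcal B_u$ and $\dim_{\cH}\mathcal B_u\le n-2$. In particular, the divergence theorem holds for bounded fields that are smooth off $\mathcal B_u$ and have integrable divergence.

\medskip\noindent
\emph{Step 1: $u$ is a small graph.}
Let $M$ be the immersed graph over $B_1\setminus\mathcal B_u$, with upward normal $\nu$, and put $f:=1-\nu\cdot e_{n+1}$. Then $\Delta_Mf\ge|A|^2/2$. The set $\mathcal B_u\setminus K$ has zero capacity, so $u\in W^{2,2}_{\mathrm{loc}}(B_1\setminus K)$ and
\[
\frac12\int_M|A|^2\psi\le\int_Mf\,\Delta_M\psi\qquad\text{for }0\le\psi\in C_c^\infty(B_1\setminus K).
\]
Now let $0\le\psi\in C_c^\infty(B_1)$. Cover a neighbourhood of $K\cap\spt\psi$ by finitely many disjoint dyadic cubes with sides $s_i$ and with $\sum s_i^{n-2+\alpha}$ arbitrarily small. We may assume that each cube is within $Cs_i$ of a point $z_i\in K$. By \cite[Lemma~3.1]{HP70}, there are smooth $\chi_i\ge0$ supported in the doubled cubes, with $|D^k\chi_i|\le C_ks_i^{-k}$, such that $\sum\chi_i\le1$ with equality on the cubes.

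All sheets give $f$ the same value $f_i$ at $z_i$, and $|f-f_i|\le Cs_i^\alpha$ over $\spt\chi_i$. Stationarity gives $\int_M\Delta_M(\psi\chi_i)=0$. Hence
\[
\frac12\int_M|A|^2\psi\Bigl(1-\sum_i\chi_i\Bigr)\le\int_Mf\Delta_M\psi-\sum_i\int_M(f-f_i)\Delta_M(\psi\chi_i)\le C+C\sum_is_i^{n-2+\alpha}.
\]
By Fatou's lemma, $D^2u\in L^2_{\mathrm{loc}}(B_1)$. Almost every line in a given direction misses $\mathcal B_u$, so $j_1u\in W^{1,2}_{\mathrm{loc}}$.

\medskip\noindent
\emph{Step 2: the differences of the sheets.}
Define the $Q^2$-valued map $w:=\sum_{\ell,m}\llbracket u^\ell-u^m\rrbracket$. It belongs to $C^{1,\alpha}\cap W^{2,2}_{\mathrm{loc}}$, and its first jet vanishes on $K$. Let $\mathcal J(p):=\sqrt{1+|p|^2}$. Off $\mathcal B_u$, each sheet of $w$ solves
\begin{equation}\label{eq:w}
\dv(aDw)=0,\qquad a:=\int_0^1D^2\mathcal J\bigl(tDu^\ell+(1-t)Du^m\bigr)\,dt.
\end{equation}
The matrix $a$ depends on the sheet. It is symmetric and close to $I$, and $|Da|\le C|D^2u|$. Integrands involving $a$ and $w$ are summed over the sheets.

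Since $K\subset\mathcal B_u$, the map $w$ does not vanish identically near any point of $K$. The function $|Dw|^2$ is real analytic on the connected set $B_1\setminus\mathcal B_u$. Therefore $|Dw|>0$ almost everywhere.

Subtracting the equations \eqref{eq:mse}, we get $|\Delta w|\le C\delta|D^2w|+C|D^2u||Dw|$. For $\chi\in C_c^1(B_s(x))$, identity \eqref{eq:outer} with $\Phi(Y)=Y$ gives
\[
\int\chi^2|D^2w|^2\le C\int\chi^2|\Delta w|^2+C\int|D\chi|^2|Dw|^2.
\]
Apply \eqref{eq:trace} to $\chi|Dw|$ and absorb, using the small slope. We obtain
\begin{equation}\label{eq:caccioppoli}
\begin{gathered}
\int\chi^2|D^2w|^2\le C\int|D\chi|^2|Dw|^2,\\
\int\chi^2|D^2u|^2|Dw|^2\le C\osc(x,s)^2\int|D\chi|^2|Dw|^2.
\end{gathered}
\end{equation}
Equation \eqref{eq:w} also gives
\begin{equation}\label{eq:caccioppoli0}
\int\chi^2|Dw|^2\le C\int|D\chi|^2|w|^2.
\end{equation}

\medskip\noindent
\emph{Step 3: unique continuation on doubling balls.}
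We claim that, for $x\in B_{3/4}$ and $s$ sufficiently small,
\begin{equation}\label{eq:ucp}
\int_{B_{4s}(x)}|Dw|^2\le4^{n+2}\int_{B_s(x)}|Dw|^2\quad\Longrightarrow\quad\int_{B_{4s}(x)}|Dw|^2\le C\int_{B'}|Dw|^2
\end{equation}
for every ball $B'\subset B_s(x)$ of radius $s/8$.

Suppose that this fails along a sequence with $s\to0$ and $C\to\infty$. Then $|Dw|=O(s^\alpha)$ on $B_{4s}(x)$, since otherwise H\"older continuity would make the infimum and supremum of $|Dw|$ comparable. So, along a subsequence, all values of $Du$ on $B_{4s}(x)$ converge to a single vector $p$. Rescale $B_{4s}(x)$ to $B_4$, and normalise $G:=Dw$ in $L^2(B_4)$. By \eqref{eq:caccioppoli} and \eqref{eq:mse}, $DG$ is bounded in $L^2(B_3)$ and $\sum g^{ij}(p)D_{ij}w\to0$ in $L^2(B_3)$. Thus $|G|$ converges in $L^2(B_3)$ to a nonzero function $G_\infty$ that vanishes on a ball.

After a linear change of variables, the operator is the Laplacian. Choose the origin and $0<r_0<r_1$ so that $B_{r_1}$ is compactly contained in the domain, and $B_{r_0}$ is the largest concentric ball on which $G_\infty=0$. With $\eta:=(r^2-|x|^2)_+$, set
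\[
H:=\int|G|^2\eta^2,\qquad I:=\int|DG|^2\eta^3,\qquad J:=\int|DG\,x|^2\eta^2.
\]
Identity \eqref{eq:outer} gives $I=6\int\eta^2\sum_\ell G^\ell\cdot(DG^\ell x)+o(1)$. Together with \eqref{eq:inner} for $X=\eta^3x$, this yields, uniformly on $[r_0,r_1]$,
\[
rH'=(n+4)H+\tfrac13I+o(1),\quad rI'=(n+4)I+12J+o(1),\quad I^2\le36HJ+o(1).
\]
Hence $(I/H)'\ge-o(1)$ locally uniformly on $(r_0,r_1]$. Since $I/H$ is bounded at $r_1$, we get $(\log H)'\le C+o(1)$ there. In the limit, $H(r)\ge cH(r_1)>0$ for all $r\in(r_0,r_1)$. This contradicts $H(r_0)=0$ and proves \eqref{eq:ucp}.

\medskip\noindent
\emph{Step 4: a weighted bound for the curvature.}
At $z\in K$, all sheets have the same coefficient matrix $a_z$. Put $|y|_z^2:=a_z^{-1}y\cdot y$ and $\eta:=(r^2-|x-z|_z^2)_+$. We claim that, for $z\in K\cap B_{1/2}$ and $r$ below a fixed radius,
\begin{equation}\label{eq:weighted}
\begin{gathered}
\int|D^2u||w|^2\eta^2\le Cr^{\alpha-1}\int|w|^2\eta^2,\\
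\int|D^2u||Dw|^2\eta^3\le Cr^{\alpha-1}\int|Dw|^2\eta^3.
\end{gathered}
\end{equation}

Write $\langle f\rangle_E:=(|E|^{-1}\int_E|f|^2)^{1/2}$. Fix $x$ with $\eta(x)>0$ and $|Dw|(x)>0$. Let $s_j:=4^{-j}r$ and $m_j:=\langle Dw\rangle_{B_{s_j}(x)}$. Let $k\ge2$ be the first index with $m_k\ge m_{k-1}/4$. It exists because $m_j\to|Dw|(x)>0$. Since $Dw$ vanishes at $z$, we have $m_0,m_1\le Cr^\alpha$. Therefore
\[
m_j\le Cs_jr^{\alpha-1}\qquad(j<k).
\]
For these $j$, estimate \eqref{eq:caccioppoli} gives $\langle D^2w\rangle_{B_{s_j/2}(x)}\le Cr^{\alpha-1}$. H\"older continuity gives $|Dw|\le Cs_j^\alpha$ on $B_{s_j}(x)$.

Let $\bar u$ be the average of the sheets of $u$, and let $\mathcal L:=\sum_{i,l}g^{il}(D\bar u(x))D_{il}$. By \eqref{eq:mse}, for $j<k$,
\[
|\mathcal L\bar u|\le Cs_j^\alpha|D^2u|\le Cs_j^\alpha(|D^2\bar u|+|D^2w|)\qquad\text{on }B_{s_j}(x).
\]
Let $\mathcal E_j$ be the ball with centre $x$ and radius $s_j/3$ for the metric in which $\mathcal L$ is the Laplacian. Then $B_{s_j/4}(x)\subset\mathcal E_j\subset B_{s_j/2}(x)$. Put $\kappa_j:=\langle D^2\bar u\rangle_{\mathcal E_j}$. Subtract from $\bar u$ the Newtonian potential of $\mathbf 1_{\mathcal E_j}\mathcal L\bar u$. The result $h$ solves $\mathcal Lh=0$ in $\mathcal E_j$, so $\langle D^2h\rangle_{\mathcal E_{j+1}}\le\langle D^2h\rangle_{\mathcal E_j}$. The $L^2$ estimate for the potential gives
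\[
\kappa_{j+1}\le\kappa_j+Cs_j^\alpha(\kappa_j+r^{\alpha-1})\qquad(j<k).
\]
By \eqref{eq:trace}, $\kappa_0\le Cr^{\alpha-1}$. As $\sum s_j^\alpha\le C$, we conclude that $\langle D^2u\rangle_{\mathcal E_j}\le Cr^{\alpha-1}$ for all $j<k$. Put $s:=s_k$. Since $B_{4s}(x)\subset\mathcal E_{k-2}$, estimate \eqref{eq:holder} gives
\[
\osc(x,2s)\le Csr^{\alpha-1}.
\]
By Cauchy--Schwarz, \eqref{eq:trace} and \eqref{eq:caccioppoli},
\[
\begin{gathered}
\int_{B_s(x)}|D^2u||w|^2\le Cr^{\alpha-1}\int_{B_{2s}(x)}\bigl(|w|^2+s^2|Dw|^2\bigr),\\
\int_{B_s(x)}|D^2u||Dw|^2\le Cr^{\alpha-1}\int_{B_{2s}(x)}|Dw|^2.
\end{gathered}
\]

There is a ball $B''\subset B_s(x)$ of radius $s/4$ with $\inf_{B''}\eta\ge c\sup_{B_s(x)}\eta$: move the centre a distance $s/2$ towards $z$. The choice of $k$ is the hypothesis of \eqref{eq:ucp}. So \eqref{eq:ucp}, \eqref{eq:caccioppoli0} and the Poincar\'e inequality for $|w|$ give
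\[
\int_{B_{2s}(x)}|Dw|^2\le C\int_{B''}|Dw|^2,\qquad \int_{B_{2s}(x)}\bigl(|w|^2+s^2|Dw|^2\bigr)\le C\int_{B''}|w|^2.
\]
This proves \eqref{eq:weighted} with all integrals restricted to $B_s(x)$. Almost every point of $\{\eta>0\}$ is the centre of such a ball, and Besicovitch's covering theorem gives \eqref{eq:weighted}.

\medskip\noindent
\emph{Step 5: almost monotonicity of the frequency.}
Fix $z\in K\cap B_{1/2}$, and use affine coordinates in which $z=0$ and $a_z=I$. On each sheet put $\mu:=ax\cdot x/|x|^2$ and $X:=ax/\mu$. Then $X\cdot x=|x|^2$, and
\[
|\mu-1|+\frac{|X-x|}{|x|}\le C|x|^\alpha,\qquad |DX-I|+|\dv(ax)-n\mu|\le C\bigl(|x|^\alpha+|x||D^2u|\bigr).
\]
Define
\[
H:=\int\mu w^2\eta^2>0,\quad I:=\int aDw\cdot Dw\,\eta^3,\quad J:=\int\mu(X\cdot Dw)^2\eta^2,\quad \sN(z,r):=\frac I{6H}.
\]
By \eqref{eq:w}, $I=6\int\mu w\,(X\cdot Dw)\eta^2$. Differentiation in $r$ gives
\[
rH'=4H-\int w^2\,ax\cdot D(\eta^2),\qquad rI'=6I-\int(aDw\cdot Dw)\,X\cdot D(\eta^3).
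\]
In the first identity we integrate by parts. In the second we use Rellich's identity, which follows from \eqref{eq:w}:
\[
\begin{aligned}
\dv\bigl((aDw\cdot Dw)X-2(X\cdot Dw)\,aDw\bigr)={}&(n-2)\,aDw\cdot Dw\\
&+O\bigl(|x|^\alpha+|x||D^2u|\bigr)|Dw|^2.
\end{aligned}
\]
The errors are controlled by \eqref{eq:weighted}. The result is
\[
rH'=(n+4+O(r^\alpha))H+\tfrac13I,\qquad rI'=(n+4+O(r^\alpha))I+12J.
\]
Consequently,
\begin{equation}\label{eq:frequency}
\begin{gathered}
r(\log H)'=n+4+2\sN+O(r^\alpha),\\
r\sN'=\frac2H\int\mu\,(X\cdot Dw-\sN w)^2\eta^2+O(r^\alpha)\sN.
\end{gathered}
\end{equation}
So $\widetilde\sN(z,r):=e^{Cr^\alpha}\sN(z,r)$ is nondecreasing for a suitable $C$. Denote its limit as $r\to0$ by $\sN(z)$. Since $|w|\le C|x|^{1+\alpha}$, the first identity in \eqref{eq:frequency} gives $\sN(z)\ge1+\alpha$.

\medskip\noindent
\emph{Step 6: pinching and flatness of $K$.}
Let $\sN_*:=\inf_{K\cap B_{1/2}}\sN$, and let $\eps\in(0,1)$. Choose $z_0\in K\cap B_{1/2}$ with $\sN(z_0)<\sN_*+\eps$. The function $\widetilde\sN(\cdot,r)$ is continuous on $K$. Hence there is a small $r_1$ such that $r_1^\alpha\le\eps$, $K':=K\cap B_{r_1}(z_0)\subset B_{1/2}$, and $\widetilde\sN(z,32r_1)\le\sN_*+\eps$ on $K'$. For $z\in K'$ and $r\le r_1$, put
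\[
\sP(z,r):=\widetilde\sN(z,8r)-\widetilde\sN(z,4r)+r^\alpha.
\]
The constants below do not depend on $\eps$. We have
\begin{equation}\label{eq:pinched}
\sP(z,r)\le2\eps,\qquad\int_0^{r_1}\sP(z,r)\,\frac{dr}r\le C\eps.
\end{equation}

Let $y\in K'$, $r\le r_1$ and $B:=B_r(y)$. By \eqref{eq:frequency} and \eqref{eq:caccioppoli0}, $\int_{B_{10r}(y)}(|w|^2+r^2|Dw|^2)\le C\int_B|w|^2$. Let $z\in K'\cap B$, and integrate the second identity of \eqref{eq:frequency} over $[4r,8r]$. In the original coordinates $X=x-z+O(r^{1+\alpha})$. We find a number $c_z$, with $|c_z-\sN_*|\le C\eps$, such that
\begin{equation}\label{eq:homogeneous}
\int_B|(x-z)\cdot Dw-c_zw|^2\le C\sP(z,r)\int_B|w|^2.
\end{equation}
Consider the quadratic form on $\R^n$ given by
\[
\mathsf q(\tau):=\min_{c\in\R}\frac{\int_B|r\,\tau\cdot Dw-cw|^2}{\int_B|w|^2}.
\]
We claim that, for small $\eps$, its two largest eigenvalues are bounded below by a positive constant.

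Suppose not. Take a sequence with $\eps\to0$ along which the second largest eigenvalue tends to zero. Rescale $B$ to $B_1$, and normalise $w$ in $L^2(B_1)$. By \eqref{eq:caccioppoli}, $|w|$ and $|Dw|$ are bounded in $W^{1,2}(B_1)$. Along a subsequence, $|w|^2\to f\ne0$ and $|Dw|^2\to\mathfrak e$ in $L^1(B_1)$, and $a$ converges uniformly to a constant matrix $a_0$. By \eqref{eq:homogeneous} with $z=y$,
\[
x\cdot Df=2\sN_*f.
\]
Moreover, there is a unit vector $\xi$ such that, for each $\tau\perp\xi$, we have $\tau\cdot Dw-c(\tau)w\to0$ in $L^2$ for some number $c(\tau)$. Thus $\tau\cdot Df=2c(\tau)f$. Commuting the operators $\tau\cdot D$ and $x\cdot D$ gives $\tau\cdot Df=0$, so $c(\tau)=0$. Hence $f$ depends only on $\xi\cdot x$, and $\sum Dw\otimes Dw\to\mathfrak e\,\xi\otimes\xi$.

For a constant vector $Y$, equation \eqref{eq:w} gives
\[
\bigl|\dv\bigl((aDw\cdot Dw)Y-2(Y\cdot Dw)\,aDw\bigr)\bigr|\le C|Y||Da||Dw|^2.
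\]
After rescaling, the right side tends to zero in $L^1$, by \eqref{eq:caccioppoli}. In the limit, the derivative of $\mathfrak e$ along $(a_0\xi\cdot\xi)Y-2(Y\cdot\xi)a_0\xi$ vanishes for every $Y$. These vectors span $\R^n$, so $\mathfrak e$ is constant. Equation \eqref{eq:w} also gives $\dv(a_0Df)=2(a_0\xi\cdot\xi)\mathfrak e$. So $f$ is a polynomial of degree at most two in $\xi\cdot x$. But $f$ is nonzero and homogeneous of degree $2\sN_*>2$. This contradiction proves the claim.

Let $\Pi$ be the projection onto the span of two top eigenvectors of $\mathsf q$. Subtracting \eqref{eq:homogeneous} at two points, we obtain
\begin{equation}\label{eq:flat}
|\Pi(z-z')|^2\le Cr^2\bigl(\sP(z,r)+\sP(z',r)\bigr)\qquad\text{for }z,z'\in K'\cap B_r(y).
\end{equation}

\medskip\noindent
\emph{Step 7: rectifiability.}
If $n=2$, then $\Pi$ is the identity. Taking $y=z'=z_0$ and $r=2|z-z_0|$ in \eqref{eq:flat} shows that $z_0$ is isolated in $K$ when $\eps$ is small.

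Let $k:=n-2\ge1$, and let $\mu$ now denote a finite measure on $K'$. In \eqref{eq:flat}, choose $z'$ so that $\sP(z',r)$ is at most its $\mu$-average over $B_r(y)$. Then
\[
D_\mu(y,r)\le Cr^{-k}\int_{B_r(y)}\sP(z,r)\,d\mu(z).
\]
Let $0\le t<s\le r_1$, and suppose that $\mu(B_\sigma(x))\le\Lambda\sigma^k$ for all $x$ and all $\sigma\in(t,2s]$. Fubini's theorem and \eqref{eq:pinched} give
\begin{equation}\label{eq:carleson}
\int_{B_s(x)}\int_t^sD_\mu(y,\sigma)\,\frac{d\sigma}\sigma\,d\mu(y)\le C\Lambda^2\eps\,s^k.
\end{equation}

Take $\mu=t^k\sum_i\delta_{z_i}$, where $\{z_i\}$ is a maximal $2t$-separated subset of $K'$. Then $D_\mu(z_i,\sigma)=0$ for $\sigma\le t$. We show by induction that $\mu(B_r(x))\le D_0r^k$ for all $x$ and all radii $r=2^jt\le r_1/2$. This is clear for $r=t$. If it holds up to $r$, a covering argument gives $\mu(B_\sigma(x))\le C(n)D_0\sigma^k$ for $t\le\sigma\le8r$. For small $\eps$, estimate \eqref{eq:carleson} and Theorem~\ref{thm:NV}(b) then give the bound at radius $2r$.

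Letting $t\to0$, we get $\cH^k(K'\cap B_r(x))\le C(n)r^k$ for all balls. Now apply \eqref{eq:carleson} to $\mu=\cH^k\mres K'$ with $t=0$. By Theorem~\ref{thm:NV}(b), $K$ is countably $k$-rectifiable near $z_0$.
\end{proof}

\section{Regularity and compactness}

\begin{theorem}[Regularity]\label{thm:regularity}
Let $n\ge2$, let $U\subset\R^{n+1}$ be open, and let $V\in\mathcal W(U)$. Then $\sing V$ is countably $(n-2)$-rectifiable. In particular, it has zero $2$-capacity relative to $V$, and $V\in\mathcal V(U)$.
\end{theorem}

\begin{proof}
We must show that $\Sigma(V)=\varnothing$. Suppose that this fails for some varifold.

\medskip\noindent
\emph{Step 1: a counterexample of least density.}
For any $V\in\mathcal W(U)$, the set $\Sigma(V)\setminus\mathcal S_{n-2}(V)$ is dense in $\Sigma(V)$. Indeed, if $\Sigma(V)\cap B\subset\mathcal S_{n-2}(V)$ for an open ball $B$, then $\sing V\cap B$ is countably $(n-2)$-rectifiable by Theorem~\ref{thm:NV}(a). This means that $\Sigma(V)\cap B=\varnothing$.

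At a point outside $\mathcal S_{n-2}(V)$, some tangent cone is an integer sum of half-hyperplanes with a common boundary. So the density there lies in $\frac12\mathbb N$. Let $\theta$ be the least density of a point of $\Sigma(V)\setminus\mathcal S_{n-2}(V)$, among all open sets $U$ and all $V\in\mathcal W(U)$. By upper semicontinuity of the density,
\begin{equation}\label{eq:minimal}
\Theta_{V'}\ge\theta\quad\text{on }\Sigma(V'),\qquad\text{for every $U'$ and every }V'\in\mathcal W(U').
\end{equation}
Fix $V$ and a point attaining the minimum, and take that point to be $0$. The results of Section~\ref{sec:decay} apply with $\Sigma=\Sigma(V)$.

\medskip\noindent
\emph{Step 2: uniform decay.}
Let $\mathbf C$ be a tangent cone at $0$ with spine of dimension at least $n-1$. The normals of its half-hyperplanes form a cylindrical set $F^0\in\mathcal F$. Along the rescalings converging to $\mathbf C$, points of $\Sigma$ can accumulate only where $\Theta_{\mathbf C}\ge\theta$, that is, on the spine. Given $\eps'>0$, we may therefore rescale so that $B_5\Subset U$ and
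\[
\sW(z,1)^{1/2}\le\eps',\qquad\sh(z,1;F^0)\le\eps'\qquad\text{for }z\in\Sigma\cap B_3.
\]
Let $\eps,\lambda$ be as in Theorem~\ref{thm:decay}, and put $b_k:=1+\sum_{i\ge k}R^{-i}<3$. We claim that
\[
\sW(z,R^{-k})^{1/2}\le\lambda^k\eps'\qquad\text{for }z\in\Sigma\cap B_{b_k}.
\]
Suppose that this holds up to $k$. Lemma~\ref{lem:drift} gives $\sh(z,R^{-k};F^0)\le C\eps'$ on $\Sigma\cap B_{b_k}$. If $C\eps'\le\eps$, then $(z,R^{-k})$ is $\eps$-admissible for every $z\in\Sigma\cap B_{b_{k+1}}$, and Theorem~\ref{thm:decay} gives the claim for $k+1$.

Thus, for some $\beta\in(0,1)$,
\begin{equation}\label{eq:power}
\sW(z,r)\le Cr^{2\beta}\qquad\text{for }z\in\Sigma\cap B_1,\ r\le1.
\end{equation}
In particular, $\Theta_V=\theta$ on $\Sigma\cap B_1$, and $\sD(x,r)\le Cr^\beta$ for $x\in\spt\|V\|\cap B_{1/2}$. Moreover, $(z,r)$ is $\eps$-admissible for all $z\in\Sigma\cap B_{1/4}$ and $r\le1/4$.

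\medskip\noindent
\emph{Step 3: every point of $\Sigma$ near $0$ is flat.}
Fix $z\in\Sigma\cap B_{1/4}$ and a small $r$. By Lemma~\ref{lem:approximation}, \eqref{eq:pointwise} and \eqref{eq:power}, there is $F\in\mathcal F$ with $\dist(\nu,F)\le C_1r^\beta$ almost everywhere in $B:=B_{2r/R}(z)$. Let $O$ be the open $2C_1r^\beta$-neighbourhood of $F$. Write $V\mres B=\sum_aV_a$, where $V_a$ is the part whose normals lie in the $a$th pair of opposite components of $O$. By \eqref{eq:power}, the constant $1$ is an allowed cutoff after rescaling. Lemma~\ref{lem:separation} shows that each $V_a$ is stationary.

Each $V_a$ belongs to $\mathcal W(B)$. Its normals are close to $\pm e$ for a fixed unit vector $e$. So its regular part is two-sided and carries the positive Jacobi field $\nu\cdot e$, which gives (S). At a regular point of $V$, the varifold $V_a$ is a sum of some of the sheets. At a point where $V$ has a planar tangent cone, $V_a$ has a tangent cone supported in the same hyperplane. This gives (H).

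Suppose that $z$ lies in the supports of two of the $V_a$. Then every $V_a$ has density less than $\theta$ at $z$, and $z\notin\Sigma(V_a)$ by \eqref{eq:minimal}. Since $\sing V\cap B\subset\bigcup_a\sing V_a$, this contradicts $z\in\Sigma$. So $V$ coincides near $z$ with a single $V_a$. All tangent cones at $z$ therefore have their normals within $Cr^\beta$ of one pair of opposite vectors. Letting $r\to0$, we see that $Q:=\theta$ is an integer and that the only tangent cone at $z$ is $Q|\nu_z^\perp|$, for some unit vector $\nu_z$.

Lemma~\ref{lem:drift} and \eqref{eq:power} now give $\sh(z,r;\{\pm\nu_z\})\le Cr^\beta$. Apply the mean value inequality to the convex function $|\nu_z\cdot(x-z)|$, and then use \eqref{eq:pointwise} at scale $r$ with $F=\{\pm\nu_z\}$. For $z\in\Sigma$ and $x\in\spt\|V\|$ near $0$, we obtain
\begin{equation}\label{eq:taylor}
|\nu_z\cdot(x-z)|\le C|x-z|^{1+\beta},\qquad\dist(\nu(x),\{\pm\nu_z\})\le C|x-z|^\beta,
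\end{equation}
the second estimate holding almost everywhere. It implies $\dist(\nu_{z'},\{\pm\nu_z\})\le C|z-z'|^\beta$ for $z,z'\in\Sigma$ near $0$.

\medskip\noindent
\emph{Step 4: graphical representation.}
Take $\nu_0=e_{n+1}$, and let $\pi$ be the projection onto $\R^n$. Restrict $V$ to a small cylinder $B^n_\rho\times(-\rho,\rho)$. By \eqref{eq:taylor}, the support stays away from the top and bottom of the cylinder, and the normals are as close to $\pm e_{n+1}$ as we wish. The set $K:=\pi(\Sigma)$ is relatively closed in $B^n_\rho$, and exactly one point of the support lies over each point of $K$.

The set $Z:=\pi(\sing V)\setminus K$ is relatively closed in $B_\rho^n\setminus K$ and countably $(n-2)$-rectifiable. Over the complement of $K\cup Z$, the varifold is locally a sum of smooth minimal graphs of small slope. Almost every segment misses $Z$. Hence the number of these graphs is constant on each component of $B_\rho^n\setminus K$, and they define a locally Lipschitz multiple-valued map $u$ there. Each component contains a ball touching $K$, and the tangent cone over the touching point shows that the number is $Q$.

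Since $Z$ has zero capacity, $u$ is a small graph on $B_\rho^n\setminus K$. For $\xi$ near $0$ and $s\le d:=\dist(\xi,K)$, Lemma~\ref{lem:trace} and \eqref{eq:taylor} give
\[
\osc(\xi,s)\le C(s/d)^\alpha d^\beta.
\]
Extend $u$ by $u(\pi(z)):=Q\llbracket z_{n+1}\rrbracket$ for $z\in\Sigma$. By \eqref{eq:taylor}, $u$ is differentiable at $\pi(z)$, with all sheets tangent to $\nu_z^\perp$. The last display controls $\mathcal G(Du(\xi),Du(\xi'))$ when $|\xi-\xi'|\le d/2$. Otherwise we compare both values with the value at a nearest point of $K$, using \eqref{eq:taylor}. Thus $u$ is $C^{1,\min\{\alpha,\beta\}}$ near $0$. Since $\Theta_V=Q$ on $\Sigma$, we have $V=\mathbf v(u)$ there.

\medskip\noindent
\emph{Step 5: conclusion.}
By Theorem~\ref{thm:dimension}, $\mathcal B_u=K\cup Z$ near $0$. So Theorem~\ref{thm:touching} applies after rescaling. It gives a ball meeting $K$ in which $K$ is countably $(n-2)$-rectifiable. Over this ball $\Sigma$ is a Lipschitz image of $K$, so $\sing V$ is countably $(n-2)$-rectifiable there. This contradicts the definition of $\Sigma$.
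\end{proof}

\begin{theorem}[Compactness]\label{thm:compactness}
For every $n\ge2$ and every open $U\subset\R^{n+1}$, we have $\mathcal W(U)=\mathcal V(U)$. Every sequence in this class with locally uniformly bounded mass has a subsequence converging to a varifold $V$ in the same class.

Moreover, there is a relatively closed set $T\subset U$, with $\dim_{\cH}T\le n-3$ and $T=\varnothing$ if $n=2$, such that the following holds. Near each point of $\spt\|V\|\setminus T$, the limit is a finite sum of stationary $C^{1,\alpha}$ multiple-valued graphs, and the subsequence converges in $C^1$ in the sense of Theorem~\ref{thm:limits}\textup{(b)}.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:regularity} gives $\mathcal W(U)\subset\mathcal V(U)$. By Theorem~\ref{thm:limits}(a), a sequence in $\mathcal V(U)$ with locally bounded mass has a subsequential limit that is stationary and satisfies (S) and (H). So the limit lies in $\mathcal W(U)$. Constant sequences give $\mathcal V(U)\subset\mathcal W(U)$.

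Let $T$ be the part of $\spt\|V\|$ not covered by the neighbourhoods of Theorem~\ref{thm:limits}(b). It is empty if $n=2$. If $n\ge3$, it is contained in $\mathcal S_{n-3}(V)$, which has dimension at most $n-3$.
\end{proof}

\begin{corollary}[Conjecture $(\star)$ of \cite{Luc26b}]\label{cor:branch}
Let $n\ge2$, $Q\ge1$ and $\alpha\in(0,1)$, and let $\Omega\subset\R^n$ be open. If $u\in C^{1,\alpha}_{\mathrm{loc}}(\Omega,\mathcal A_Q(\R))$ has stationary graph, then $\mathcal B_u$ is countably $(n-2)$-rectifiable. In particular, it has zero Sobolev $2$-capacity.
\end{corollary}

\begin{proof}
The upward normal orients the regular part of $\mathbf v(u)$, and its last component is a positive Jacobi field. This gives (S), and Theorem~\ref{thm:dimension} gives (H). By Theorem~\ref{thm:regularity}, $\sing\mathbf v(u)$ is countably $(n-2)$-rectifiable, and hence so is its projection $\mathcal B_u$.
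\end{proof}

\begin{remark}
The hypothesis and the conclusion of Theorem~\ref{thm:regularity} are sharp in size. Three half-hyperplanes meeting at equal angles form a stationary varifold that satisfies \textup{(S)} and is singular along an $(n-1)$-plane. So the vanishing of the measure in \textup{(H)} cannot be replaced by local finiteness. The branched stable hypersurfaces of \cite{SW07} have singular sets of dimension exactly $n-2$.
\end{remark}

\end{document}
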